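\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\def\C{{\mathbb{C}}}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\N{{\mathbb{N}}}
\newcommand{\Pu}[1]{{#1\{\{T\}\}}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\size}{size}

\begin{document}

\title{Discrete Restriction for Polynomials of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the large degree form of the discrete restriction conjecture for a single polynomial. For all $p\ge2$ and $\eps>0$, and every integer polynomial $f$ whose degree is large in terms of $p$ and $\eps$, the set $\{f(1),\ldots,f(N)\}$ has $\Lambda(p)$ constant $O(N^\eps)$. When the coefficients of the exponential sum are mildly spread out, we obtain an asymptotic formula for its even moments with no loss.
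\end{abstract}

\section{Introduction}\label{sec-intro}

Let $f\in\Z[x]$ have degree $d\ge2$ and write $e(t)=e^{2\pi it}$. This paper is about the inequality
\begin{equation}\label{eq-goal}
\Big\|\sum_{m=1}^N a_m\,e(\alpha f(m))\Big\|_{L^p[0,1]}\ll N^\eps\Big(\sum_{m=1}^N|a_m|^2\Big)^{1/2},
\end{equation}
where the $a_m$ are arbitrary complex numbers. The problem goes back to Rudin's work on $\Lambda(p)$ sets \cite{Rud60}. Its analogue for the curve $(m,f(m))$ is the periodic Strichartz problem of Bourgain \cite{Bou93}. One expects \eqref{eq-goal} to hold for $p\le 2d$. The divisor bound gives it for $p\le4$, and gives the analogue for the curve for $p\le6$. We show that \eqref{eq-goal} holds for any given $p$ and $\eps$, and for {\em every} polynomial $f$, once $d$ is large enough. Since $\eps$ is fixed before $d$, this does not prove the conjecture for a fixed degree (see Section~\ref{sec-conjecture}).

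Estimates for larger $p$ have come from the circle method, from Vinogradov's mean value theorem and from elementary arguments \cite{HL13,BDG16,Woo19,HW22}. For a fixed large $p$ they lose a power of $N$ that does not go to zero as $d$ grows. More is known when all the $a_m$ are equal. The closest result to ours is due to Salberger and Wooley \cite{SW10}, who showed that almost all solutions of $x_1^d+\cdots+x_s^d=y_1^d+\cdots+y_s^d$ are diagonal when $d\ge(2s-1)^{4s}$. Earlier, Heath-Brown \cite{HB02} bounded the number of representations by three $d$-th powers, and Browning \cite{Brn05} treated equal sums of two or three values of a general polynomial. To our knowledge, a bound of the form \eqref{eq-goal} for all $p$ is new.

As in \cite{SW10,ELV23}, we apply the determinant method \cite{BP89,HB02} repeatedly. This places the integer solutions of $\sum_i\pm f(x_i)=0$ on $O(N^\eps)$ varieties whose degree does not depend on $f$. To handle arbitrary coefficients we have to understand all of these varieties, in every dimension. The new step is Theorem~\ref{thm-poles}, which implies that on such a variety each non-constant coordinate is an algebraic function of one other coordinate. Its proof combines Abel's method of eliminating unknown functions by differentiation (see \cite{PP15}) with the technique of evaluating an identity on a series solution that has a pole \cite{KRS96,DKL14}.

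\paragraph{Organization:} The results are stated in Section~\ref{sec-results}. Section~\ref{sec-lemmas} proves two lemmas on Puiseux series, and Section~\ref{sec-proofpoles} uses them to prove Theorem~\ref{thm-poles}. The mean value estimate, Theorem~\ref{thm-main}, is proved in Section~\ref{sec-proofmain}. In Section~\ref{sec-explicit} we give explicit polynomials whose values form a $B_h$ set after very few deletions. Section~\ref{sec-conjecture} describes what remains open.

\section{Mean Values and Varieties of Low Degree}\label{sec-results}

We write $[N]=\{1,\ldots,N\}$. For $a\in\C^N$ let
$$
S_a(\alpha)=\sum_{m=1}^N a_m\,e(\alpha f(m)).
$$

\begin{thm}\label{thm-main}
For every integer $s\ge2$ and every $\eps>0$ there is a $d_0=d_0(s,\eps)$ with the following property. Let $f\in\Z[x]$ have degree $d\ge d_0$. Then, for all $N\ge1$ and $a\in\C^N$,
\begin{equation}\label{eq-upper}
\int_0^1|S_a(\alpha)|^{2s}\,d\alpha\ll_{d,s,\eps}N^\eps\|a\|_2^{2s}
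\end{equation}
and
\begin{equation}\label{eq-asymp}
\int_0^1|S_a(\alpha)|^{2s}\,d\alpha=s!\,\|a\|_2^{2s}+O_{f,s,\eps}\big(N^\eps\|a\|_\infty^2\|a\|_2^{2s-2}\big).
\end{equation}
\end{thm}

The constant in \eqref{eq-upper} does not depend on the coefficients of $f$. Taking $2s\ge p$ gives \eqref{eq-goal}. Replacing $a_m$ by $a_me(\beta m)$ and integrating over $\beta$ gives a Strichartz estimate.

\begin{cor}\label{cor-strichartz}
Let $p\ge2$ and $\eps>0$. If the degree $d$ of $f\in\Z[x]$ is large enough in terms of $p$ and $\eps$, then
$$
\Big\|\sum_{m=1}^Na_m\,e(\beta m+\alpha f(m))\Big\|_{L^p([0,1]^2)}\ll_{d,p,\eps}N^\eps\|a\|_2 .
$$
\end{cor}

Applying \eqref{eq-asymp} to an indicator function shows that diagonal solutions dominate in every set of size at least $N^{2\eps}$.

\begin{cor}\label{cor-sets}
If $\deg f\ge d_0(s,\eps)$ then, for every $A\subset[N]$, the equation
$$
f(x_1)+\cdots+f(x_s)=f(x_{s+1})+\cdots+f(x_{2s})
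$$
has $s!\,|A|^s+O_{f,s,\eps}(N^\eps|A|^{s-1})$ solutions in $A^{2s}$.
\end{cor}

We now state the geometric result behind Theorem~\ref{thm-main}. For an algebraically closed field $k$ of characteristic zero, let $\Pu{k}=\bigcup_q k((T^{1/q}))$ be the field of Puiseux series. It is algebraically closed. We write $\ord$ for the least exponent in a series, with $\ord 0=\infty$.

Let $Z\subset\C^n$ be an irreducible variety, and view the coordinates $x_1,\ldots,x_n$ as elements of its function field $K=\C(Z)$. An index $i$ is {\em moving} if $x_i$ is not constant. Two moving indices $i,j$ are equivalent if $x_i$ and $x_j$ are algebraically dependent over $\C$. We call the equivalence classes {\em blocks}. For a block $I$, let $L_I$ be the field of elements of $K$ that are algebraic over $\C(x_i)$, where $i$ is any element of $I$. A {\em branch at $x_i=\infty$} is a $\C$-embedding $\phi:L_I\to\Pu{\C}$ with $\phi(x_i)=1/T$. Branches exist because $\Pu{\C}$ is algebraically closed.

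\begin{thm}\label{thm-poles}
For all integers $n,\Delta\ge1$ there is a $C=C(n,\Delta)\ge0$ with the following property. Let $Z\subset\C^n$ be irreducible of degree at most $\Delta$, and let $f_1,\ldots,f_n\in\C[x]$ be polynomials of arbitrary degrees such that $f_1(x_1)+\cdots+f_n(x_n)$ vanishes on $Z$. Then, for every block $I$, every $i\in I$ and every branch $\phi$ at $x_i=\infty$,
$$
\ord\phi\Big(\sum_{j\in I}f_j(x_j)\Big)\ge-C .
$$
In particular, if all the $f_j$ have degree larger than $C$, then every block has at least two elements.
\end{thm}

The last sentence follows from the inequality, since $\ord f_i(1/T)=-\deg f_i$.

\section{Two Lemmas on Puiseux Series}\label{sec-lemmas}

In this section and the next, $Z\subset\C^n$ is irreducible of dimension $r\ge1$ and degree at most $\Delta$. We use B\'ezout's inequality and the following standard fact on projections (see \cite[Section 3.2]{DKL14}). If $V$ is irreducible of dimension $r$ and degree $\delta$, then the closure of any coordinate projection of $V$ has degree at most $\delta$, and any $r+1$ coordinates satisfy a nonzero polynomial relation on $V$ of degree at most $\delta$.

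For $g\in K$, let $\size(g)$ be the least $D$ such that $g$ is a quotient of two polynomials in $x_1,\ldots,x_n$ of degree at most $D$. The size of a sum, product or quotient is at most the sum of the sizes.

A {\em frame} is a set $B\subset[n]$ such that $x_B=(x_j)_{j\in B}$ is a transcendence basis of $K$ over $\C$. The partial derivatives of $\C(x_B)$ extend uniquely to commuting derivations $\partial_j$ of $K$, for $j\in B$. They depend on the frame. Given $i\in B$, let $k$ be an algebraic closure of $\C(x_{B\setminus i})$. An {\em expansion for $(B,i)$} is an embedding $\psi:K\to\Pu{k}$ that fixes $\C(x_{B\setminus i})$ and sends $x_i$ to $1/T$.

\subsection{Functions of bounded size}

\begin{lem}\label{lem-size}
Let $B$ be a frame, let $i\in B$ and let $g\in K$ be nonzero.
\begin{enumerate}
\item The size of $\partial_ig$ is bounded in terms of $n$, $\Delta$ and $\size(g)$.
\item Every expansion $\psi$ for $(B,i)$ satisfies $|\ord\psi(g)|\le\Delta(\size(g)+1)$.
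\end{enumerate}
\end{lem}

\begin{proof}
For $l\notin B$, let $Q(x_B,x_l)$ be a nonzero polynomial of least degree that vanishes on $Z$. It has degree at most $\Delta$ and it involves $x_l$. By minimality $\partial Q/\partial x_l$ does not vanish on $Z$. Implicit differentiation gives $\size(\partial_ix_l)\le\Delta$, and the first item follows from the chain rule.

For the second item write $g=P/Q$ with $P,Q$ of degree at most $\size(g)$, and put $E=\Delta(\size(g)+1)$. The closure of the graph of $g$ is an $r$-dimensional component of $(Z\times\C)\cap\{yQ=P\}$, so it has degree at most $E$. Hence there is a nontrivial relation $\sum_mc_m(x_B)g^m=0$ in which the $c_m$ are polynomials of degree at most $E$. Each nonzero $c_m$ has $-E\le\ord\psi(c_m)\le0$. The least order among the terms of a vanishing sum occurs twice. So there are $m\ne m'$, with $c_m$ and $c_{m'}$ nonzero, for which
$$
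(m-m')\ord\psi(g)=\ord\psi(c_{m'})-\ord\psi(c_m).
$$
This gives $|\ord\psi(g)|\le E$.
\end{proof}

\subsection{Undoing a derivative}

Fix a block $I$, an index $i\in I$ and a branch $\phi$ at $x_i=\infty$. For any frame $B$ containing $i$, the branch $\phi$ extends to an expansion for $(B,i)$. Indeed, the elements $x_{B\setminus i}$ are algebraically independent over $L_I$. Inside $\Pu{k}$ they are also algebraically independent over $\Pu{\C}$, as one sees by comparing coefficients of each power of $T$. So $\phi$ extends to $L_I(x_{B\setminus i})$, fixing these elements, and then to the algebraic extension $K$.

For a block $J$ and an integer $b\ge1$, let $M_J(b)$ be the set of elements of $K$ that can be written as
\begin{equation}\label{eq-rep}
g_1F_1+\cdots+g_tF_t,\qquad t\le b,\quad \size(g_m)\le b,\quad F_m\in L_J .
\end{equation}
The sizes of the $F_m$ are not restricted. Let $P(b)\subset M_I(b)$ be the set of elements that have a representation \eqref{eq-rep}, with $J=I$, in which $\ord\phi(F_m)\ge-b$ for all $m$. By Lemma~\ref{lem-size}, every expansion $\psi$ that extends $\phi$ satisfies
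\begin{equation}\label{eq-smallpole}
\ord\psi(G)\ge-b-\Delta(b+1)\qquad\text{for all }G\in P(b).
\end{equation}

\begin{lem}\label{lem-integrate}
For every $b$ there is a $b'=b'(n,\Delta,b)$ such that the following holds in every frame $B$ containing $i$. If $G\in M_I(b)$ and $\partial_iG\in P(b)$, then $G\in P(b')$.
\end{lem}

\begin{proof}
We may assume $G\ne0$. Extend $\phi$ to an expansion $\psi$ for $(B,i)$. On $\Pu{k}$ let $D_i=-T^2\,d/dT$, and for $j\in B\setminus i$ let $D_j$ apply $\partial/\partial x_j$ to each coefficient. Then $\psi\circ\partial_j=D_j\circ\psi$ for all $j\in B$, because both sides are derivations on $K$ and they agree on $\C(x_B)$.

The operator $D_i$ raises the order of a series of negative order by exactly one. So \eqref{eq-smallpole}, applied to $\partial_iG$, gives $\ord\psi(G)\ge-c$ with $c=b+\Delta(b+1)+1$. The other operators $D_j$ never lower the order. Let $\Theta$ be the set of monomials in the derivations $\partial_j$ with $j\in B\setminus i$, including the identity. We get
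\begin{equation}\label{eq-theta}
\ord\psi(\theta G)\ge-c\qquad\text{for all }\theta\in\Theta .
\end{equation}

It remains to pass from $G$ to its coefficients. Write $G=\sum_{m\le t}g_mF_m$ as in \eqref{eq-rep}. Keeping only a maximal independent subset of the $g_m$, we may assume that they are linearly independent over $L_I$.

The common kernel of the $\partial_j$, $j\in B\setminus i$, is $L_I$. They clearly kill $L_I$. Conversely, if they kill $F\in K$, then they kill the coefficients of the monic minimal polynomial of $F$ over $\C(x_B)$, and so these coefficients lie in $\C(x_i)$.

We now use the usual generalized Wronskian argument. Let $V_q\subset K^t$ be the $K$-span of the vectors $(\theta g_1,\ldots,\theta g_t)$ with $\theta\in\Theta$ of order at most $q$. If $V_q=V_{q+1}$, then $V_q$ is stable under $\Theta$ and the sequence is constant from then on. Since $\dim V_0=1$, the space $V_{t-1}$ is stable. Consider its basis in reduced echelon form. The derivative of a basis vector lies in $V_{t-1}$ and vanishes in all pivot positions, so it is zero. The basis therefore has entries in $L_I$. If $V_{t-1}$ were a proper subspace, it would lie in a hyperplane defined over $L_I$, contradicting the independence of the $g_m$. Hence $V_{t-1}=K^t$.

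Choose $\theta_1,\ldots,\theta_t\in\Theta$ of order less than $t$ such that the matrix $W=(\theta_lg_m)$ is invertible. Since $F_m\in L_I$,
$$
\theta_lG=\sum_{m\le t}(\theta_lg_m)F_m,\qquad l\in[t].
$$
By Cramer's rule and the first item of Lemma~\ref{lem-size}, the entries of $W^{-1}$ have size bounded in terms of $n,\Delta,b$. By the second item their orders are bounded from below. Together with \eqref{eq-theta}, this bounds $\ord\phi(F_m)=\ord\psi(F_m)$ from below in terms of $n,\Delta,b$.
\end{proof}

\begin{remark}
The set $P(b)$ does not depend on a frame. This matters because we will apply Lemma~\ref{lem-integrate} in several frames, each with its own expansion.
\end{remark}

\section{Proof of Theorem~\ref{thm-poles}}\label{sec-proofpoles}

In this section `bounded' means bounded in terms of $n$ and $\Delta$. Let $I_1=I,I_2,\ldots,I_q$ be the blocks and put $G_l=\sum_{j\in I_l}f_j(x_j)$. The indices that are not moving contribute a constant, which we add to $G_1$. This does not affect the conclusion. We then have
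\begin{equation}\label{eq-relation}
G_1+\cdots+G_q=0,\qquad G_l\in M_{I_l}(b),
\end{equation}
with $b=1$. We will remove $G_q,\ldots,G_2$ by differentiation and then undo the derivatives.

Suppose that we have a relation \eqref{eq-relation} with $q\ge2$, and that $G_q=\sum_{m\le t}g_mF_m$ as in \eqref{eq-rep}, with $g_1\ne0$. Pick $j\in I_q$. Since $x_i$ and $x_j$ are algebraically independent, some frame contains both $i$ and $j$. Let $\partial$ be the derivation $\partial_i$ of this frame. One {\em step} replaces every $G_l$ by
$$
G_l'=\partial(G_l/g_1).
$$
The new elements again sum to zero. The derivation $\partial$ kills $x_j$, and hence all of $L_{I_q}$. Therefore
$$
G_q'=\sum_{m=2}^t\partial(g_m/g_1)\,F_m
$$
has one term fewer than $G_q$. For any $l$, any $u\in I_l$ and any $F\in L_{I_l}$ we have
$$
\partial(gF)=(\partial g)\,F+(g\,\partial x_u)\,\frac{dF}{dx_u},\qquad\frac{dF}{dx_u}\in L_{I_l}.
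$$
So Lemma~\ref{lem-size} shows that $G_l'\in M_{I_l}(b'')$ for all $l$, where $b''$ depends only on $n,\Delta,b$.

After at most $b$ steps the last summand is zero, and we have a relation \eqref{eq-relation} with $q-1$ summands and a larger, still bounded, value of $b$. We repeat this until one summand is left. Since $q\le n$, the total number of steps is bounded. Following the first summand through the process gives a sequence
$$
G_1=H_0,\ H_1,\ \ldots,\ H_w=0,\qquad H_{v+1}=\partial^{(v)}(H_v/g^{(v)}).
$$
Here $w$ is bounded, each $g^{(v)}$ is nonzero of bounded size, each $\partial^{(v)}$ is the derivation $\partial_i$ of some frame, and each $H_v/g^{(v)}$ lies in $M_I(b)$ for a bounded $b$.

We now go backwards. Clearly $H_w\in P(1)$. Suppose that $H_{v+1}\in P(b_1)$ with $b_1$ bounded. Lemma~\ref{lem-integrate} gives $H_v/g^{(v)}\in P(b_2)$ with $b_2$ bounded, and then $H_v\in P(b_2+\size(g^{(v)}))$. After $w$ such deductions we find that $G_1\in P(b)$ for a bounded $b$. Since $G_1\in L_I$, inequality \eqref{eq-smallpole} gives the required lower bound on $\ord\phi(G_1)$. \qed

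\section{Proof of Theorem~\ref{thm-main}}\label{sec-proofmain}

We use the determinant method in the following form. It is due to Heath-Brown \cite{HB02} for hypersurfaces and to Broberg \cite{Brb04} in general; see Salberger \cite{Sal07} for the dependence of the constants on the degree alone. It is usually stated for rational points on a projective variety, and we apply it to the projective closure of $V$.

\begin{thm}\label{thm-det}
Let $V\subset\C^n$ be an irreducible variety defined over $\Q$, of dimension $r\ge1$ and degree $\delta$, and let $\eta>0$. Then $V\cap[N]^n$ is covered by $O_{n,\delta,\eta}(N^{(r+1)/\delta^{1/r}+\eta})$ hypersurfaces defined over $\Q$, each of degree $O_{n,\delta,\eta}(1)$ and none containing $V$.
\end{thm}

We may assume $\eps\le1$. Put $n=2s$, and let $X\subset\C^n$ be the hypersurface
\begin{equation}\label{eq-X}
f(x_1)+\cdots+f(x_s)=f(x_{s+1})+\cdots+f(x_{2s}).
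\end{equation}

\begin{claim}\label{claim-cover}
If $\Delta\ge(2n^2/\eps)^n$, then $X\cap[N]^n$ is covered by $O_{d,n,\eps}(N^\eps)$ irreducible subvarieties of $X$ of degree at most $\Delta$. Some of these may be points.
\end{claim}

\begin{proof}
Let $V$ be an irreducible variety defined over $\overline\Q$, of dimension $r<n$ and degree $\delta$. We show by induction on $r$ that $V\cap[N]^n$ is covered by $O_{n,\delta,\eps}(N^{r\eps/n})$ irreducible subvarieties of $V$ of degree at most $\Delta$. The claim follows by applying this to the components of $X$.

If $\delta\le\Delta$, which includes the case $r=0$, we take $V$ itself. If $V$ is not defined over $\Q$, then its integer points lie in $V\cap V'$ for a conjugate $V'\ne V$, and we apply the induction hypothesis to the components of this intersection. In the remaining case $(r+1)/\delta^{1/r}\le n/\Delta^{1/n}\le\eps/(2n)$. Theorem~\ref{thm-det} with $\eta=\eps/(2n)$ gives $O(N^{\eps/n})$ hypersurfaces. By B\'ezout's inequality each meets $V$ in $O(1)$ components of degree $O(1)$ and of smaller dimension, and we apply the induction hypothesis to these.
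\end{proof}

Fix $\Delta=\lceil(2n^2/\eps)^n\rceil$, let $C=C(n,\Delta)$ be given by Theorem~\ref{thm-poles}, and assume that
$$
d\ge d_0:=C+2\Delta^2+2 .
$$
Blocks of size two need separate treatment. Let $\Gamma=\{Q(x,y)=0\}$ be an irreducible plane curve of degree at most $\Delta$ on which neither coordinate is constant, and let $\sigma=\pm1$. We call $(\Gamma,\sigma)$ {\em special} if every root $y\in\Pu{\C}$ of $Q(1/T,y)$ satisfies
$$
\ord\big(f(y)-\sigma f(1/T)\big)\ge-C .
$$
The line $y=x$ with $\sigma=1$ is special, and we call it the trivial pair.

\begin{claim}\label{claim-pairs}
There are at most $2d$ special pairs. If $(\Gamma,\sigma)$ is special and not trivial, then $\Gamma$ has finitely many points with positive integer coordinates.
\end{claim}

\begin{proof}
By Hensel's lemma, the $d$ roots of $f(Y)=\sigma f(1/T)$ have the form $Y_\zeta=\zeta/T+(\text{higher terms})$, with $\zeta^d=\sigma$. Let $y$ be a root belonging to a special pair. Then $\ord\prod_\zeta(y-Y_\zeta)\ge-C>-d$, so some factor has order greater than $-1$. All the other factors then have order exactly $-1$. Hence there is a unique $\zeta$ with
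$$
\ord(y-Y_\zeta)\ge d-1-C>2\Delta^2 .
$$
Suppose that roots $y,y'$ of two special pairs give the same $\zeta$. Then the signs agree and $\ord(y-y')>2\Delta^2$. The triple $(1/T,y,y')$ is an expansion of a component of the space curve $\{Q(x,y)=Q'(x,y')=0\}$, which has degree at most $\Delta^2$. The second item of Lemma~\ref{lem-size}, applied on this component, forces $y=y'$. So the two plane curves are equal. Since $\zeta^{2d}=1$, there are at most $2d$ special pairs.

Now suppose that $\Gamma$ has infinitely many positive integer points. Their $x$-coordinates are unbounded. For large $x$ all points of $\Gamma$ are given by its Puiseux roots, which converge. So along a subsequence $y/x$ tends to the number $\zeta$ attached to one of these roots. The limit is a nonnegative real number, so $\zeta=1$. This value already belongs to the trivial pair.
\end{proof}

We can now prove the theorem. Normalize so that $\|a\|_2=1$ and put $\mu=\|a\|_\infty\le1$. By orthogonality,
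\begin{equation}\label{eq-orth}
\int_0^1|S_a(\alpha)|^{2s}\,d\alpha=\sum_{x\in X\cap[N]^n}a_{x_1}\cdots a_{x_s}\overline{a_{x_{s+1}}\cdots a_{x_{2s}}} .
\end{equation}
Let $Z$ be one of the varieties from Claim~\ref{claim-cover}, and let
$$
w(Z)=\sum_{x\in Z\cap[N]^n}\ \prod_{i=1}^n|a_{x_i}| .
$$
For a block $I$ of $Z$, let $w_I$ be the sum of $\prod_{i\in I}|a_{x_i}|$ over the projection of $Z\cap[N]^n$ to the coordinates in $I$. If $c$ indices are not moving, then $w(Z)\le\mu^c\prod_Iw_I$.

By Theorem~\ref{thm-poles}, every block $I$ contains two distinct indices $i,j$. Any two coordinates in $I$ satisfy an irreducible equation of degree at most $\Delta$ that involves both of them. So each value of one coordinate in $I$ occurs in at most $\Delta^{|I|-1}$ points of the projection. Using $|a_{x_i}a_{x_j}|\le(|a_{x_i}|^2+|a_{x_j}|^2)/2$, and bounding the other factors by $\mu$, we get
$$
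w_I\le\Delta^{|I|-1}\mu^{|I|-2}.
$$
If $Z$ has $q$ blocks, then $q\le s$ and
\begin{equation}\label{eq-weight}
w(Z)\le\Delta^n\mu^{2s-2q}\le\Delta^n .
\end{equation}
Summing over the $O(N^\eps)$ varieties proves \eqref{eq-upper}.

Call a solution of \eqref{eq-X} {\em diagonal} if its last $s$ entries are a permutation of its first $s$ entries. A tuple $(x_1,\ldots,x_s)$ has $s!$ permutations unless it has a repeated entry. So the diagonal solutions contribute $s!+O_s(\sum_m|a_m|^4)=s!+O_s(\mu^2)$ to \eqref{eq-orth}. To prove \eqref{eq-asymp} it is enough to show that each $Z$ either has $w(Z)=O(\mu^2)$ or contains only diagonal solutions.

If $q<s$, this follows from \eqref{eq-weight}. If $q=s$, then all indices are moving and all blocks have size two. For a block $I=\{i,j\}$, let $\Gamma$ be the closure of the projection of $Z$ to these two coordinates. Let $\sigma=1$ if $i$ and $j$ are on opposite sides of \eqref{eq-X}, and $\sigma=-1$ otherwise. Every Puiseux root of $\Gamma$ defines an embedding of $\C(x_i,x_j)$ that extends to a branch at $x_i=\infty$. So $(\Gamma,\sigma)$ is special by Theorem~\ref{thm-poles}. If all $s$ of these pairs are trivial, then $Z$ contains only diagonal solutions. Otherwise Claim~\ref{claim-pairs} shows that some $w_I$ has $O_{f,s,\eps}(1)$ terms, each at most $\mu^2$. Then $w(Z)=O_{f,s,\eps}(\mu^2)$, and \eqref{eq-asymp} follows. \qed

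\section{An Explicit Polynomial With Few Coincidences}\label{sec-explicit}

A set of integers is a {\em $B_h$ set} if a sum of $h$ of its elements determines the summands up to order. Erd\H{o}s and Graham \cite{EG80} asked whether the values of some polynomial form a $B_2$ set; see also Ruzsa \cite{Ruz01}. Claim~\ref{claim-cover} gives an approximate answer for every $h$.

\begin{thm}\label{thm-bh}
Let $h\ge2$ and $0<\eps\le1$. Put $n=2h$, $\Delta=\lceil(2n^2/\eps)^n\rceil$ and $D=2n^5\Delta^2+1$, and let
$$
f(x)=\sum_{j=1}^nx^{d_j},\qquad d_j=D(\Delta+1)^{j-1}.
$$
There is a set $E\subset\N$ with $|E\cap[N]|=O_{h,\eps}(N^\eps)$ such that $\{f(m):m\in\N\setminus E\}$ is a $B_h$ set.
\end{thm}

We use the following consequence of the theorem of Brownawell and Masser \cite{BM86}. Let $u_1+\cdots+u_t=0$ be a sum of nonzero rational functions on a smooth projective complex curve of genus $g$, with no vanishing proper subsum. If all their zeros and poles lie in a set $\Sig$, then every ratio $u_l/u_{l'}$ has degree at most $\binom t2(|\Sigma|+2g)$. Bounds of this kind have long been used for sums of high powers \cite{NS79}.

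\begin{proof}[Proof of Theorem~\ref{thm-bh}]
Let $1\le s\le h$. Call a solution of \eqref{eq-X} in positive integers {\em reduced} if no entry on the left equals an entry on the right. We show that a subvariety $Z\subset X$ as in Claim~\ref{claim-cover} contains no reduced solution unless it is a point. It follows that there are $O(N^\eps)$ reduced solutions in $[N]^{2s}$, and we take $E$ to be the set of largest entries of reduced solutions, over all $s\le h$. Any violation of the $B_h$ property gives a reduced solution after equal terms are cancelled, so this proves the theorem.

Suppose that $\dim Z\ge1$ and that $Z$ contains a point with positive coordinates. Consider those functions $x_i$ and $x_i/x_l$ that are not constant on $Z$. Choose a smooth point of $Z$ with nonzero coordinates and a tangent vector there on which none of their differentials vanishes. A linear section transversal to $Z$ at this point gives an irreducible curve $\Gamma\subset Z$ of degree at most $\Delta$ with this tangent vector. All of these functions remain non-constant on $\Gamma$.

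On the normalization of the projective closure of $\Gamma$, equation \eqref{eq-X} is a vanishing sum of at most $n^2+1$ terms. They are the powers $\pm x_i^{d_j}$ with $i$ moving, and possibly a constant. The genus is at most $\Delta^2$ and there are at most $(n+1)\Delta$ zeros and poles. Split the sum into minimal vanishing subsums. The ratio of two terms in one subsum has degree at most $n^4(n+3)\Delta^2<D$.

Each moving coordinate has degree between $1$ and $\Delta$. So $x_i^{d_j}$ has degree at least $D$, and for $j>j'$ the ratio $x_i^{d_j}/x_l^{d_{j'}}$ has degree at least $d_j-\Delta d_{j'}\ge D$. Also $(x_i/x_l)^{d_j}$ has degree at least $D$ unless $x_i/x_l$ is constant. Hence each subsum consists of powers of proportional coordinates with a single exponent.

Fix a moving index $i$, and let $J$ be the set of $l$ for which $\lambda_l=x_l/x_i$ is constant on $Z$. These constants are positive, and we have shown that $\sum_{l\in J}\pm\lambda_l^{d_j}=0$ for all $j\in[n]$, with the signs of \eqref{eq-X}. By Descartes' rule of signs, the vectors $(\lambda^{d_1},\ldots,\lambda^{d_n})$ for at most $n$ distinct positive numbers $\lambda$ are linearly independent. So the signs of the indices with $\lambda_l=1$ sum to zero. Thus $x_l=x_i$ on $Z$ for some $l$ on the other side of the equation, and $Z$ contains no reduced solution.
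\end{proof}

\section{Connection to the Conjectures in Fixed Degree}\label{sec-conjecture}

Some lower bound on the degree is necessary in Theorem~\ref{thm-main}. If all $a_m=1$, then the interval $0\le\alpha\le c_fN^{-d}$ contributes $\gg N^{2s-d}$ to the $2s$-th moment, so \eqref{eq-upper} requires $d\ge s-\eps$. Apart from the factor $N^\eps$, the error term in Corollary~\ref{cor-sets} is the natural one, since the number of diagonal solutions already differs from $s!\,|A|^s$ by a quantity of order $|A|^{s-1}$.

The full conjecture says that \eqref{eq-upper} holds for every $\eps>0$ as soon as $d\ge s$. Our result falls short of this in two ways. First, the threshold $d_0(s,\eps)$ is very large. The proof is effective, but we have not computed it. Second, for a fixed degree we obtain a fixed positive exponent, which tends to zero only as $d\to\infty$. The factor $N^\eps$ comes entirely from the number of varieties in Claim~\ref{claim-cover}. Each of them contributes a bounded amount by \eqref{eq-weight}, so any improvement in that count would carry over to Theorem~\ref{thm-main}.

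\end{document}
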